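\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}
\usepackage{anysize}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\inte}{int}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\mass}{\mathbf M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Waist of the torus for maps to manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C23, 49Q20, 53C42, 28A75}
\keywords{waist inequality, flat torus, minimal submanifold, min-max}

\begin{abstract}
We find the exact waist of an orthogonal flat torus for Lipschitz maps to Euclidean space, in every codimension. This answers, for such maps, a question of Akopyan, Hubard and Karasev. The proof rests on a two-point monotonicity formula, which gives a sharp volume bound for null-homologous minimal submanifolds of any codimension.
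\end{abstract}

\maketitle

\section{Introduction}

In~\cite{kv} Gromov's waist theorem for the sphere~\cite{gr,mem} was carried over from maps to $\R^k$ to maps to arbitrary $k$-manifolds, with the same bound. For a flat torus the target makes a difference.

Throughout, $n=m+k$ with $m,k\ge 1$, and $\cH^m$ is the Hausdorff measure. Let $\T_a$ be the product of circles of lengths $a_1\le\dots\le a_n$. Akopyan, Hubard and Karasev~\cite[Section~4]{ahk}, building on~\cite{kl,kv}, showed that a continuous map from $\T_a$ to a $k$-manifold has a fiber of lower Minkowski content at least $a_1\cdots a_m$. The projection to a $k$-torus attains this bound. They asked what happens when the target is $\R^k$, and gave maps to $\R^k$ all of whose fibers have volume at most $2a_1\cdots a_m$. We show that these maps are optimal.

\begin{thm}\label{main}
Let $h\colon \T_a\to M$ be a Lipschitz map to a connected orientable smooth $k$-manifold. Assume that $h^*\colon H^k(M;\R)\to H^k(\T_a;\R)$ is zero, which is automatic for $M=\R^k$. Then
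$$
\sup_{z\in M}\cH^m(h^{-1}(z))\ge 2a_1\cdots a_m .
$$
For every $M$ and every $a$ some smooth null-homotopic $h$ gives equality.
\end{thm}

For $k=1$ this follows from the isoperimetric inequality for halves of the torus~\cite{had,bm}, and the case $m=1$ is elementary. For two-dimensional flat tori all the widths are computed in~\cite{sun}. In the remaining range $2\le k\le n-2$ the two known methods stop at the factor~$1$. The convex partitions of~\cite{gr,mem,kv} give the same bound for all targets. The min-max method~\cite{alm65,pitts} bounds the waist by the volume of the smallest minimal variety, and a single coordinate subtorus is such a variety.

Our argument keeps track of the orientation and the homology class of the min-max variety, and uses them in an integral over pairs of its points. It needs the fibers to be integral cycles of controlled mass. So we do not prove the theorem for merely continuous maps, and we obtain no estimate for $\eps$-neighborhoods of fibers.

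\section{The corresponding inequality for minimal cycles}

We use integral currents and varifolds as in~\cite{fed,simon}. The weight measures of a current $S$ and a varifold $V$ are $\mu_S$ and $\mu_V$, and their total masses are $\mass(S)$ and $\mass(V)$. The varifold induced by $S$ is $v(S)$.

\begin{defn}
A flat torus $\T=\R^n/\Lambda$ is \emph{isotropic} if it has volume $1$ and the orthogonal transformations preserving $\Lambda$ act irreducibly on $\R^n$.
\end{defn}

The cubic torus $\R^n/\mathbb Z^n$ is isotropic. So are, after scaling, the tori of the irreducible root lattices and of the Leech lattice. A Cartesian power of an isotropic torus is isotropic. From now on $\T$ denotes an isotropic torus. We identify $H_m(\T;\R)$ with $\bigwedge^m\R^n$ by pairing with constant forms, and give it the Euclidean norm.

\begin{defn}
A \emph{minimal cycle} in $\T$ is a pair $(S,V)$ consisting of an integral $m$-cycle $S$ and a nonzero stationary integral $m$-varifold $V$, such that $\mu_S\le\mu_V$, and $\mu_S=\mu_V$ on the set where $V$ has density $1$.
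\end{defn}

Every closed oriented minimally immersed $m$-manifold gives a minimal cycle. The definition allows singularities. It also allows sheets of opposite orientation to cancel in $S$ while they are still counted in $V$.

\begin{thm}\label{two-point}
Every minimal cycle $(S,V)$ in an isotropic torus satisfies
$$
\mass(V)^2+\bigl|[S]\bigr|^2\ge 2\,\mass(V).
$$
In particular, $\mass(V)\ge 2$ if $S$ is null-homologous.
\end{thm}

In the cubic torus equality holds both for one coordinate subtorus and for two parallel ones with opposite orientations. The resulting waist inequality holds for more general domains than $\T_a$.

\begin{thm}\label{general}
Let $X$ be a closed connected oriented Riemannian $n$-manifold and $g\colon X\to\T$ a smooth map of nonzero degree to an isotropic torus. Put $\lambda=\max\|\bigwedge^m dg\|$. Let $h\colon X\to M$ be a Lipschitz map to a connected orientable smooth $k$-manifold, with $h^*=0$ on $H^k(M;\R)$. Then
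$$
\sup_{z\in M}\cH^m(h^{-1}(z))\ge 2/\lambda .
$$
\end{thm}

\begin{rem}
The proof shows that the Almgren--Pitts width of the cubic torus, for null-homologous cycles with integer coefficients, equals $2$ in every codimension. Theorem~\ref{general} with $g=\mathrm{id}$ is also sharp for some non-orthogonal tori, namely for powers of an isotropic torus $\T_0$ when $\dim\T_0$ divides $m$.
\end{rem}

\section{Variational facts}

This section produces a minimal cycle from a family of cycles. The scheme is that of Almgren and Pitts~\cite{alm65,pitts}: tightening, a combinatorial deformation, and replacements. Their theorem gives a stationary integral varifold, but we also need a cycle that accompanies it. Such relations between varifolds and cycles were found by White~\cite{white} for limits with bounded first variation, and by Marques and Neves~\cite{mn} for min-max hypersurfaces. We give a full proof in the form we need.

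We use the following standard results: the Federer--Fleming compactness theorem, slicing, the constancy theorem, the monotonicity formula, and Allard's rectifiability, integral compactness and regularity theorems~\cite{allard,fed,simon}. All balls in $\T$ are taken small enough to be Euclidean.

\subsection{The degree of a family}

Let $\cZ$ be the group of integral $m$-cycles in $\T$ with the flat norm $\mathcal F$. By the isoperimetric inequality, an integral $j$-cycle $R$ with small $\mathcal F(R)$ bounds an integral current of mass at most $C\mathcal F(R)$. By the monotonicity formula, a filling $A$ of least mass lies within distance $C\mass(A)^{1/(j+1)}$ of $\spt R$. Here $C$ depends only on $\T$.

\begin{defn}
A map to a metric space is \emph{$\delta$-continuous} if every point has a neighborhood whose image has diameter less than $\delta$.
\end{defn}

Let $Y$ be a closed connected oriented Riemannian $k$-manifold and $\Phi\colon Y\to\cZ$ a $\delta$-continuous map, with $\delta$ small in terms of $\T$. Following~\cite{alm62}, define a chain map $A$ on the singular simplices that lie in the neighborhoods from the definition. For a point $y$ put $A(y)=\Phi(y)$. Inductively let $A(\sigma)$ be a filling of $A(\partial\sigma)$ of least mass. For $1\le\dim\sigma\le k$ these fillings have mass $O(\delta)$. For $\dim\sigma=k+1$ the $n$-cycle $A(\partial\sigma)$ has small mass, so it vanishes. Therefore $A$ sends the fundamental class of $Y$ to an integer multiple $\deg\Phi\cdot[\T]$.

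Two chain maps built from small fillings, whose values on points are close, are chain homotopic by the same construction. Hence $\deg\Phi$ does not depend on the choices, and it is unchanged by uniformly small perturbations of $\Phi$. Applying the construction to $Y\times[0,1]$ shows that it is unchanged by $\delta$-continuous homotopies. The homology class of $\Phi(y)$ does not depend on $y$, and it has the same invariance properties.

The rest of this section proves the following.

\begin{thm}\label{minmax}
Let $\Phi\colon Y\to\cZ$ be continuous, with $\deg\Phi\ne0$ and $\mass(\Phi(y))\le L_0$ for all $y$. Then there is a minimal cycle $(S,V)$ with $[S]=[\Phi(y)]$ and $\mass(V)\le L_0$.
\end{thm}

\subsection{The space of pairs}

Consider the group of pairs $P=(S,V)$, where $S\in\cZ$ and $V$ is a finite signed measure on $\T\times G(n,m)$. Put
$$
\mass(P)=\int dV,\qquad
|P|=\mathcal F(S)+\sup\Bigl\{\int f\,dV : |f|\le1,\ \operatorname{Lip}f\le1\Bigr\}.
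$$
Let $\cP$ be the closure of $\{(S,v(S)):S\in\cZ\}$. For $(S,V)\in\cP$ the measure $V$ is a varifold, and $\mu_S\le\mu_V$ by lower semicontinuity of mass. Consequently the sets $\{P\in\cP:\mass(P)\le L\}$ are compact.

\begin{lem}\label{glue}
Let $(S,V),(S',V')\in\cP$. Let $K\subset\T$ be a closed set such that $\mu_V(\partial K)=\mu_{V'}(\partial K)=0$ and $S=S'$ near $\partial K$. Then the pair equal to $(S',V')$ on $K$ and to $(S,V)$ outside $K$ belongs to $\cP$.
\end{lem}

\begin{proof}
Take cycles $S_i$ and $S_i'$ whose pairs converge to the given ones. Write $S_i=S+\partial A_i$ and $S_i'=S'+\partial A_i'$, with $\mass(A_i)+\mass(A_i')\to0$. Choose $r_i\to0$ so that the slices of $A_i$ and $A_i'$ at distance $r_i$ from $K$ are integral and have masses tending to zero. Let $K_i$ be the $r_i$-neighborhood of $K$.

The current $R=S+(S'-S)|_K$ is a cycle, and the cycles
$$
R_i=R+\partial\bigl(A_i'|_{K_i}+A_i|_{\T\setminus K_i}\bigr)
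$$
converge to it. For large $i$ the cycle $R_i$ differs from $S_i'|_{K_i}+S_i|_{\T\setminus K_i}$ only by the two slices. So $v(R_i)\to V'|_K+V|_{\T\setminus K}$.
\end{proof}

\begin{lem}\label{convex}
For every $S\in\cZ$ the set $\{V:(S,V)\in\cP\}$ is convex.
\end{lem}

\begin{proof}
First, this set is closed under adding an arbitrary varifold $W$. Indeed, $(0,W)=\lim(D_i,v(D_i))$, where $D_i$ is a sum of boundaries of many small and very thin $(m+1)$-dimensional boxes, with the large faces parallel to suitable planes. If $(S_i,v(S_i))\to(S,V)$, then after a small generic translation of $D_i$ we have $v(S_i+D_i)=v(S_i)+v(D_i)\to V+W$.

Second, the set is closed under deleting the part of $V$ that lies over the atoms of $\mu_V$. To see this, use Lemma~\ref{glue} to insert $(S,v(S))$ in small balls around finitely many atoms. Let the radii tend to zero, and then exhaust the atoms.

It remains to consider $sV'+(1-s)V$, where $\mu_V$ and $\mu_{V'}$ have no atoms. Cut $\T$ into small closed parallelepipeds $Q$ whose boundaries are null for both measures. Select each one independently with probability $s$, and apply Lemma~\ref{glue} to the union of the selected ones. The integral of a continuous function $f$ against the resulting random varifold has mean $s\int f\,dV'+(1-s)\int f\,dV$. Its variance is at most
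$$
\max|f|^2\sum_Q\bigl(\mu_V(Q)+\mu_{V'}(Q)\bigr)^2,
$$
which tends to zero with the mesh. Since $\cP$ is closed, the claim follows.
\end{proof}

\subsection{The width and tightening}

Call a sequence of maps $\varphi_i\colon Y\to\cP$ \emph{admissible} if $\varphi_i$ is $\delta_i$-continuous with $\delta_i\to0$, and the first components have the same degree and homology class as $\Phi$. Put
$$
L=\inf_{(\varphi_i)}\ \limsup_{i\to\infty}\ \sup_{y\in Y}\mass(\varphi_i(y)).
$$
In constructing admissible sequences it is enough that the values approach $\cP$ uniformly, because we can then replace them by nearby points of $\cP$.

\begin{lem}\label{tight}
We have $0<L\le L_0$. The infimum is attained by a sequence such that every limit of values $\varphi_i(y_i)$, $i\to\infty$, with mass $L$ lies in the compact set
$$
\mathcal C=\{(S,V)\in\cP:\ [S]=[\Phi(y)],\ \mass(V)=L,\ V\text{ is stationary}\}.
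$$
\end{lem}

\begin{proof}
A family of very small mass is close to the zero family, so it has degree zero. Thus $L>0$.

For the upper bound we use the idea of Cellina's approximate selections~\cite{cel}. Triangulate $Y$, with vertices $y_j$ and barycentric coordinates $\beta_j$, and consider the continuous map
$$
y\mapsto\Bigl(\Phi(y),\ \sum_j\beta_j(y)\,v(\Phi(y_j))\Bigr).
$$
Its values have mass at most $L_0$. As the mesh tends to zero, every limit of its values has the form $(\Phi(y),V)$, where $V$ is a convex combination of $k+1$ varifolds $V_j$ with $(\Phi(y),V_j)\in\cP$. By Lemma~\ref{convex} and compactness, the values approach $\cP$ uniformly. So $L\le L_0$. A diagonal sequence attains the infimum.

Let $\xi_1,\xi_2,\dots$ be vector fields dense in the unit ball of $C^1$, and let $\delta V$ denote the first variation. For $P=(S,V)\in\cP$ of mass at most $L+1$ put
$$
e(P)=\sum_j2^{-j}\,\delta V(\xi_j)^2,\qquad
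\xi_P=-\sum_j2^{-j}\,\delta V(\xi_j)\,\xi_j .
$$
Then $\delta V(\xi_P)=-e(P)$ and $\|\xi_P\|_{C^1}^2\le e(P)$. Let $G_s(P)\in\cP$ be the image of $P$ under $x\mapsto x+s\,\xi_P(x)$. For $0\le s\le s_0$, with a small fixed $s_0$, this map is a diffeomorphism and
$$
\mass(G_s(P))\le\mass(P)-s\,e(P)/2 .
$$
The map $(s,P)\mapsto G_s(P)$ is continuous on a compact set. So composing a minimizing sequence with $G_{s_0}$ gives another admissible minimizing sequence. A limit of its values is $G_{s_0}(P)$ for some $P$ with $\mass(P)\le L$. If this limit has mass $L$, then $e(P)=0$. Hence the limit equals $P$, and it is stationary.
\end{proof}

\subsection{Almost minimizing pairs}

\begin{defn}
Let $K\subset\T$ be closed. A \emph{$\delta$-chain in $K$} is a sequence $P_0,\dots,P_l$ in $\cP$, with $l\ge0$, whose terms agree outside $K$ and satisfy
$$
|P_{j+1}-P_j|\le\delta,\qquad \mass(P_j)\le\mass(P_0)+\delta .
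$$
Its \emph{gain} is $\mass(P_0)-\mass(P_l)$.

A pair $P\in\cP$ is \emph{reducible in $K$} if there is $\eps>0$ with the following property: for every $\delta>0$, every $P'\in\cP$ with $|P'-P|<\eps$ starts a $\delta$-chain in $K$ of gain at least $\eps$. Otherwise $P$ is \emph{almost minimizing in $K$}.
\end{defn}

\begin{lem}\label{comb}
There is $P\in\mathcal C$ such that all but finitely many points of $\T$ are centers of closed balls in which $P$ is almost minimizing.
\end{lem}

\begin{proof}
Choose $c=c(Y)$ so that for small $s$ and any maximal $s$-separated set $\{y_j\}\subset Y$, each open ball $O_j=B_{2s}(y_j)$ meets fewer than $c$ of the others.

Suppose the lemma fails. Then every $P\in\mathcal C$ is reducible, with a common $\eps(P)$, in each of $c$ closed balls of a common radius $r(P)$ whose centers are more than $4r(P)$ apart. Cover $\mathcal C$ by the $\eps(P^b)$-neighborhoods of finitely many pairs $P^b$. Take the sequence $\varphi_i$ of Lemma~\ref{tight}. There is $\eps>0$, smaller than all $\eps(P^b)$, such that for large $i$ every value of $\varphi_i$ with mass at least $L-\eps$ lies in one of these neighborhoods.

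Fix a large $i$. Take $s$ so small that each $\varphi_i(O_j)$ has diameter less than $\delta_i$. Let $\chi_j\colon Y\to[0,1]$ be continuous, supported in $O_j$, and equal to $1$ on the closed $s$-ball around $y_j$. Call $j$ \emph{high} if $\mass(\varphi_i(y_j))\ge L-\eps$. To a high index attach a pair $P^b$ whose neighborhood contains $\varphi_i(y_j)$.

Go through the high indices in order of nondecreasing $r(P^b)$. For each one, select a ball $K_j$ among its $c$ balls, disjoint from all previously selected $K_{j'}$ with $O_j\cap O_{j'}\neq\emptyset$. This is possible, since an earlier ball meets at most one of the $c$ candidates. Take a $\delta_i$-chain in $K_j$ that starts at $\varphi_i(y_j)$ and has gain at least $\eps$. Write it as a step function $\gamma_j\colon[0,1]\to\cP$, and put
$$
\psi_i(y,t)=\varphi_i(y)+\sum_{j\text{ high}}\bigl(\gamma_j(t\chi_j(y))-\gamma_j(0)\bigr),\qquad 0\le t\le1 .
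$$
This homotopy is $(c+1)\delta_i$-continuous.

Its values approach $\cP$ uniformly as $i\to\infty$. Indeed, the balls come from a fixed finite list, and those involved at one point $y$ are disjoint. So every sequence of values has a subsequence converging to some $P+\sum_j(P_j-P)$. Here $P,P_j\in\cP$, and $P_j=P$ outside the $j$-th of several disjoint closed balls. This pair is in $\cP$ by Lemma~\ref{glue}, applied to slightly larger balls.

For each $y$ there is $j$ with $\chi_j(y)=1$. If $j$ is not high, then $\mass(\varphi_i(y))<L-\eps+\delta_i$. If $j$ is high, its term in $\psi_i(y,1)$ has mass at most $-\eps$. In both cases the other terms add at most $c\delta_i$. Therefore $\sup_y\mass(\psi_i(y,1))\le L-\eps+o(1)$, which contradicts the definition of $L$.
\end{proof}

\subsection{Replacements}

\begin{lem}\label{replace}
Let $P=(S,V)\in\cP$ be almost minimizing in a closed ball $D$, with $V$ stationary in $\T$. Let $K\subset\inte D$ be compact. Then there is $P^*=(S^*,V^*)\in\cP$ such that:

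1) $P^*=P$ outside $K$, and $\mass(P^*)=\mass(P)$;

2) $V^*$ is stationary in $\T$;

3) $P^*$ is a limit of pairs $(S_i,V_i)\in\cP$ such that, in $\inte K$, the varifold $V_i$ is stationary and equals $v(S_i)$.
\end{lem}

\begin{proof}
There are $P_i\to P$ and $\delta_i>0$ such that every $\delta_i$-chain in $D$ starting at $P_i$ has gain less than $1/i$. The set of endpoints of $\delta_i$-chains in $K$ starting at $P_i$ is compact, since a limit of endpoints can be reached in one more step. Let $P_i^*=(S_i,V_i)$ be an endpoint of least mass, and let $P^*$ be a subsequential limit. Then 1) holds.

Consider a continuous path in $\cP$ starting at $P_i^*$ along which the mass does not increase. It can be subdivided and appended to the chain. So if the path changes the pair only in $K$, it cannot lower the mass. If it changes the pair only in $D$, it lowers the mass by less than $1/i$.

Taking flows of vector fields as paths, we see that $V_i$ is stationary in $\inte K$. Next let $B\subset\inte K$ be a closed ball with $\mu_{V_i}(\partial B)=0$. By Lemmas~\ref{glue} and~\ref{convex}, the linear path from $V_i$ to $v(S_i)|_B+V_i|_{\T\setminus B}$, with $S_i$ fixed, lies in $\cP$. It follows that $\mu_{V_i}=\mu_{S_i}$ in $\inte K$. By the rectifiability theorem $V_i=v(S_i)$ there, which is 3).

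Suppose $\delta V^*(\xi)<0$ for a field $\xi$ supported in $\inte D$. Then the flow of $\xi$ over a short fixed time lowers the mass of all pairs near $P^*$, monotonically and by a definite amount. This is impossible for $P_i^*$ with large $i$. So $V^*$ is stationary in $\inte D$. It is stationary outside $K$ by 1), and 2) follows.
\end{proof}

\begin{lem}\label{structure}
For $P$ and $D$ as in Lemma~\ref{replace}, the varifold $V$ is integral in $\inte D$. Moreover $\mu_S=\mu_V$ on the part of $\inte D$ where $V$ has density $1$.
\end{lem}

\begin{proof}
Let $p\in\spt\mu_V\cap\inte D$. For small $r$ take a replacement in $K=\{r\le|x-p|\le2r\}$. Suppose $V^*$ vanishes in $\inte K$. Then its part in the closed ball of radius $r$ is nonzero and stationary, which is impossible, as the field $x-p$ shows. So $\spt\mu_{V^*}$ contains a point $q\in\inte K$.

By 3) and Allard's compactness theorem, $V^*$ is integral near $q$, so its density at $q$ is at least $1$. By 1), 2) and monotonicity,
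$$
\mu_V(B_{3r}(p))=\mu_{V^*}(B_{3r}(p))\ge\mu_{V^*}(B_r(q))\ge\omega_mr^m,
$$
where $\omega_m$ is the volume of the unit $m$-ball. So $V$ has positive density on its support in $\inte D$, and it is rectifiable there.

Now let $p$ be a point where $V$ has a tangent plane $\Pi$ with multiplicity $\theta>0$. Take replacements in the closed balls of radius $r$ around $p$ and magnify them by $1/r$. Along a sequence $r\to0$ they converge locally to a pair $(R,W)$ in $\R^n$. Here $R$ is a locally integral cycle with $\mu_R\le\mu_W$. The varifold $W$ is stationary and equals $\theta\,v(\Pi)$ outside the closed unit ball.

Test $W$ with the field $\Pi^\perp x$, cut off outside a larger ball. The divergence of this field along a plane $\Pi'$ at a point of the unit ball is $\tr(\Pi'\Pi^\perp)\ge0$, and the rest of $W$ contributes zero. So almost all planes of $W$ equal $\Pi$. Stationarity then says that $\mu_W$ is invariant under translations along $\Pi$. Hence $W=\theta\,v(\Pi)$ everywhere. By the constancy theorem $R=\theta'[\Pi]$ for an integer $\theta'$.

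By 3) and a diagonal choice, in the open unit ball $(R,W)$ is a limit of pairs $(R_i,v(R_i))$, with $R_i$ a cycle and $v(R_i)$ stationary. So $\theta$ is an integer.

Suppose $\theta=1$. By Allard's regularity theorem, near the origin the $v(R_i)$ are graphs of multiplicity one converging to $\Pi$ in $C^1$. By constancy $R_i$ is the graph with one of its two orientations, and so $\theta'=\pm1$. Since $S^*=S$ outside the ball of radius $r$, it follows that $\mu_S$ has positive upper density at $p$. The density of $\mu_S$ is an integer $\cH^m$-almost everywhere, and this gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{minmax}]
Take the pair of Lemma~\ref{comb} and apply Lemma~\ref{structure}. The finitely many exceptional points carry no mass, by monotonicity.
\end{proof}

\section{Proof of Theorem~\ref{two-point}}

We integrate a heat kernel, as in the monotonicity formulas of Huisken and Hamilton~\cite{hui,ham}, but over pairs of points. Integrals over pairs of points have been used for sharp isoperimetric inequalities since the work of Banchoff and Pohl~\cite{bp}; see~\cite{cgw,iso} for recent examples.

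Let
$$
p_t(x)=(4\pi t)^{-n/2}\sum_{w\in\Lambda}e^{-|x+w|^2/4t},\qquad
\rho_t(x)=\frac{p_t(x)}{p_t(0)^{k/n}} .
$$
Then $\partial_tp_t=\Delta p_t$. Since $\T$ has volume $1$, we have $\rho_t\to1$ uniformly as $t\to\infty$. As $t\to0$ we have $p_t(0)\sim(4\pi t)^{-n/2}$, and so, uniformly in $x\in\R^n$,
\begin{equation}\label{small-t}
\rho_t(x)\ge(1-o(1))\,(4\pi t)^{-m/2}e^{-|x|^2/4t}.
\end{equation}

For a symmetric matrix $H$ let $D_H$ be the symmetric operator on $\bigwedge^m\R^n$ given by
$$
D_H(u_1\wedge\dots\wedge u_m)=\sum_j u_1\wedge\dots\wedge Hu_j\wedge\dots\wedge u_m .
$$
If $H$ has eigenvalues $\eta_1,\dots,\eta_n$, then $D_H$ has the eigenvalues $\eta_{i_1}+\dots+\eta_{i_m}$, where $i_1<\dots<i_m$. If $\tau$ is a unit simple $m$-vector, then $\langle D_H\tau,\tau\rangle$ is the trace of $H$ over the plane of $\tau$.

\begin{lem}\label{kernel}
For every $\zeta\in\bigwedge^m\R^n$, simple or not,
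$$
\langle D_{\nabla^2\rho_t}\,\zeta,\zeta\rangle\le\partial_t\rho_t\cdot|\zeta|^2 .
$$
\end{lem}

\begin{proof}
Write $p=p_t$. We use the inequality of Regev and Stephens-Davidowitz~\cite{rsd}:
\begin{equation}\label{rsd}
p(x)^2p(y)^2\le p(0)^2\,p(x+y)\,p(x-y).
\end{equation}
We recall its proof. For $c\in\Lambda/2\Lambda$ put $q_c(x)=(4\pi t)^{-n/2}\sum_{w\in c}e^{-|x+w|^2/8t}$. The parallelogram law gives $p(x)p(y)=\sum_cq_c(x+y)\,q_c(x-y)$. In particular $\sum_cq_c(x)^2=p(x)p(0)$, and the Cauchy--Schwarz inequality gives~\eqref{rsd}.

Since $\T$ is isotropic, $\nabla^2p(0)=-\kappa\,p(0)I$ for a number $\kappa=\kappa(t)$. Then $\partial_tp(0)=-n\kappa\,p(0)$, and hence $\partial_t\rho_t=\Delta\rho_t+k\kappa\rho_t$.

By~\eqref{rsd} we have $p(x+y)+p(x-y)\ge2p(x)p(y)/p(0)$. Expanding to second order at $y=0$ shows that the matrix
$$
E=\nabla^2\rho_t+\kappa\rho_tI
$$
is positive semidefinite. So all eigenvalues of $D_E$ are at most $\tr E$. Therefore all eigenvalues of $D_{\nabla^2\rho_t}=D_E-m\kappa\rho_t$ are at most
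$$
\tr E-m\kappa\rho_t=\Delta\rho_t+k\kappa\rho_t=\partial_t\rho_t .
$$
\end{proof}

Let $(S,V)$ be a minimal cycle, $\mu=\mu_V$, and $\theta$ the density of $V$. Choose measurably a unit simple $m$-vector $\tau(x)$ spanning the tangent plane of $V$, so that $S=f\tau\mu$ with $0\le f\le1$. Almost everywhere either $\theta\ge2$, or $\theta=f=1$. In both cases
\begin{equation}\label{two}
\theta\,(1+f^2)\ge2 .
\end{equation}

Let $\nu$ be the measure on pairs $(x,\tau)$ obtained from $\mu$ by giving the orientations $\pm\tau(x)$ the weights $(1\pm f(x))/2$. Forgetting the orientation turns $\nu$ into $V$. Integrating a form against $\nu$ gives its value on $S$, and in particular $\int\tau\,d\nu=[S]$.

Fix $y\in\T$ and an $m$-vector $\tau'$. Put $\xi(x)=\nabla\rho_t(x-y)$ and $H=\nabla^2\rho_t(x-y)$. Since $V$ is stationary,
\begin{equation}\label{stat}
\int\langle D_H\tau,\tau\rangle\,d\nu(x,\tau)=\delta V(\xi)=0 .
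\end{equation}
For the constant form $\omega=\langle\,\cdot\,,\tau'\rangle$, Cartan's formula gives $d(\iota_\xi\omega)=\omega\circ D_H$. Since $S$ is a cycle,
\begin{equation}\label{closed}
\int\langle D_H\tau,\tau'\rangle\,d\nu(x,\tau)=S(d\,\iota_\xi\omega)=0 .
\end{equation}
Now integrate over $(y,\tau')$ against $\nu$. Using~\eqref{stat} in each of the two variables, and~\eqref{closed} for the mixed term, we get
\begin{equation}\label{sum}
\iint\langle D_H(\tau+\tau'),\tau+\tau'\rangle\,d\nu(x,\tau)\,d\nu(y,\tau')=0 .
\end{equation}

Define
$$
\begin{aligned}
J(t)&=\frac12\iint|\tau+\tau'|^2\,\rho_t(x-y)\,d\nu(x,\tau)\,d\nu(y,\tau')\\
&=\iint\bigl(1+f(x)f(y)\langle\tau(x),\tau(y)\rangle\bigr)\,\rho_t(x-y)\,d\mu(x)\,d\mu(y).
\end{aligned}
$$
Lemma~\ref{kernel} with $\zeta=\tau+\tau'$, together with~\eqref{sum}, gives the monotonicity formula
$$
J'(t)\ge0 .
$$
As $t\to\infty$ we have $J(t)\to\mass(V)^2+|[S]|^2$.

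It remains to let $t\to0$. At $\mu$-almost every $y$ the varifold $V$ has a tangent plane and $f\tau$ is approximately continuous. At such a point the blow-ups of the nonnegative measure $(1+\langle f\tau,f(y)\tau(y)\rangle)\,\mu$ converge to $\theta(y)(1+f(y)^2)$ times Lebesgue measure on the tangent plane. By~\eqref{small-t}, the lower limit of the integral in $x$ is at least $\theta(y)(1+f(y)^2)$. Fatou's lemma and~\eqref{two} now give
$$
\mass(V)^2+\bigl|[S]\bigr|^2\ge\lim_{t\to0}J(t)\ge\int\theta\,(1+f^2)\,d\mu\ge2\,\mass(V).
$$
This proves Theorem~\ref{two-point}.

\section{Proofs of Theorems~\ref{general} and~\ref{main}}

If $M$ is closed, put $Y=M$. Otherwise $h(X)$ lies in a compact connected $k$-dimensional submanifold with nonempty boundary, and we let $Y$ be its double. In that case $h\colon X\to Y$ is not surjective. So in both cases $h^*=0$ on $H^k(Y;\R)$. We may assume that
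$$
\ell=\sup_z\cH^m(h^{-1}(z))<\infty .
$$

\begin{lem}\label{fibers}
There is a continuous family $\Phi\colon Y\to\cZ$ of null-homologous cycles of mass at most $\lambda\ell$, with $\deg\Phi=\pm\deg g$.
\end{lem}

\begin{proof}
We use slicing by Lipschitz maps~\cite[4.3]{fed}. For $z$ in a set $Y_0\subset Y$ of full measure, the slice $\langle X,h,z\rangle$ is an integral cycle on $h^{-1}(z)$ with multiplicity at most one. For each small open ball $U\ni z$, its class in $H_m(h^{-1}(U);\R)$ is Poincar\'e dual to the pull-back of the generator of $H_c^k(U)$. For $z\in Y_0$ put $\Phi(z)=g_*\langle X,h,z\rangle$. These cycles are null-homologous and have mass at most $\lambda\ell$.

Put $Z(z)=g(h^{-1}(z))$. This is a compact set of finite $\cH^m$-measure. Let $N(z,\eps)$ be the open $\eps$-neighborhood of $g(h^{-1}(B_\eps(z)))$. As $\eps\to0$ these sets form a basis of neighborhoods of $Z(z)$.

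\emph{Continuity.} Fix $z_0\in Y$ and let $z,z'\in Y_0\cap B_\eps(z_0)$. Then $\Phi(z)-\Phi(z')=\partial F$ for a real normal current $F$ supported in $N(z_0,\eps)$. Let $\pi\colon\T\to\R^{m+1}/\mathbb Z^{m+1}$ be a continuous homomorphism. The current $\pi_*F$ is given by a function $u$ whose total variation is at most $C(\pi)\lambda\ell$.

The function $u$ vanishes outside $\pi(N(z_0,\eps))$. The measure of this set tends to zero with $\eps$, because $\pi(Z(z_0))$ is a compact null set. By the Sobolev and H\"older inequalities, $\|u\|_{L^1}\to0$. Hence for every smooth $m$-form $\omega$
$$
(\Phi(z)-\Phi(z'))(\pi^*\omega)=\int u\,d\omega\longrightarrow0\qquad(\eps\to0).
$$
The forms $\pi^*\omega$, over all $\pi$ and $\omega$, span a space that contains all $m$-forms with trigonometric polynomial coefficients. Since the masses are bounded, the compactness theorem shows that $\Phi(z)$ has a limit in $\cZ$ as $z\to z_0$.

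So $\Phi$ extends continuously to $Y$, with the same mass bound. The cycle $\Phi(z)$ is supported in $Z(z)$, and its class in $H_m(N(z,\eps);\R)$ is still the image of the Poincar\'e dual class described above.

\emph{Degree.} By Szpilrajn's theorem~\cite[Chapter~VII]{hw} the set $Z(z)$ has topological dimension at most $m$. So its \v Cech cohomology vanishes in degrees above $m$. By continuity of \v Cech cohomology and compactness of $Y$, for each $\eps>0$ there is $\eps'>0$ such that
$$
H_j(N(z,\eps');\R)\to H_j(N(z,\eps);\R)
$$
is zero for all $z$ and all $j>m$. Choose small numbers $\eps_0<\dots<\eps_k$ so that this holds with $\eps'=2\eps_{i-1}$ and $\eps=\eps_i$ for each $i$.

Take a fine smooth triangulation of $Y$, and let $A$ be the chain map of least mass fillings that defines $\deg\Phi$. Take a smooth map $\tilde h$, uniformly close to $h$ and transverse to all simplices. With suitable orientations $\tilde A(\sigma)=g_*\tilde h^{-1}(\sigma)$ is a chain map, and $\tilde A(Y)=\pm\deg g\cdot[\T]$. Pick a vertex $z_\sigma$ in each simplex $\sigma$. If the triangulation is fine enough and $\tilde h$ is close enough to $h$, both $A(\sigma)$ and $\tilde A(\sigma)$ are supported in $N(z_\sigma,\eps_0)$. For a vertex they are homologous in this set.

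By induction on $i=\dim\sigma$ we now find real normal currents $F(\sigma)$ in $N(z_\sigma,\eps_i)$ with
$$
\partial F(\sigma)=A(\sigma)-\tilde A(\sigma)-F(\partial\sigma).
$$
Indeed, for $i\ge1$ the right-hand side is a cycle of dimension $m+i$ in $N(z_\sigma,2\eps_{i-1})$. For $i=k$ the current $F(\sigma)$ has dimension $n+1$, so it is zero. Summing over the $k$-simplices gives $A(Y)=\tilde A(Y)$.
\end{proof}

By Lemma~\ref{fibers} and Theorem~\ref{minmax}, there is a minimal cycle $(S,V)$ in $\T$ with $[S]=0$ and $\mass(V)\le\lambda\ell$. By Theorem~\ref{two-point}, $\mass(V)\ge2$. This proves Theorem~\ref{general}.

For Theorem~\ref{main} take $X=\T_a$, $\T=\R^n/\mathbb Z^n$ and $g(x)=(x_1/a_1,\dots,x_n/a_n)$. Then $\lambda=(a_1\cdots a_m)^{-1}$, which gives the inequality.

The maps that give equality are those of~\cite{ahk}, where the construction is credited to Mabillard. There is a smooth embedding $(S^1)^{k-1}\times[-1,1]\to\R^k$, obtained by induction from tubular neighborhoods. Folding the last circle onto $[-1,1]$ therefore gives a smooth map $(S^1)^k\to\R^k$ with at most two preimages of each point. Compose it with the projection of $\T_a$ to the last $k$ circles, and with a chart $\R^k\to M$. Each fiber of the resulting map consists of at most two subtori of volume $a_1\cdots a_m$.

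\end{document}
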